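\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Homeo}{\operatorname{Homeo}_+}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Haken homology spheres and left-orders]{Haken integer homology three-spheres have left-orderable fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an irreducible integer homology three-sphere containing an incompressible surface of any positive genus has left-orderable fundamental group. We also show that the fundamental group of every closed orientable hyperbolic Haken manifold acts faithfully on the circle. The proof uses sutured manifold hierarchies that are symmetric under a reflection, Hall's marriage theorem, and an amalgamation procedure for circular orders.
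\end{abstract}
\maketitle

\section{Introduction}

One way to study all three-manifold groups at once is to represent them in a single fixed group. Integer homology three-spheres are the hard case, because their groups have no non-trivial abelian quotients. For the target $SU(2)$, Problem 3.105(A) of Kirby's list \cite{Kirby} asks whether $S^3$ is the only one without a non-trivial representation. The other much studied target is $\Homeo(\R)$, in which a countable group embeds exactly when it is left-orderable. The L-space conjecture \cite{BGW,Juhasz}, together with the conjectured classification of homology sphere L-spaces, predicts the following.

\begin{conjecture}\label{conj}
If $Y$ is an irreducible integer homology three-sphere other than $S^3$ and the Poincar\'e sphere, then $\pi_1(Y)$ is left-orderable.
\end{conjecture}

This is known for Seifert fibered manifolds \cite{BRW}, for graph manifolds \cite{CLW,BB}, and for hyperbolic manifolds with a taut foliation or a pseudo-Anosov flow \cite{CD}.

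When $Y$ contains an incompressible torus, three parallel results are available. Such a $Y$ is not an L-space \cite{Eftekhary,HRW}. Its group has an irreducible $SU(2)$-representation, by Lidman, Pinz\'on-Caicedo and Zentner \cite{LPZ}, and it is left-orderable, by Boyer, Gordon and Hu \cite{BGH}. Each proof compares the two sides of the torus inside a space of dimension one or two, such as the pillowcase or the circle of slopes. To our knowledge none of these results has been extended to incompressible surfaces of higher genus, which is the case that arises for hyperbolic manifolds. We extend the third. Recall that a closed orientable three-manifold is \emph{Haken} if it is irreducible and contains an embedded two-sided incompressible surface of positive genus.

\begin{theorem}\label{thm:main}
Let $Y$ be a Haken integer homology three-sphere. Then $\pi_1(Y)$ is left-orderable.
\end{theorem}

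This reduces Conjecture~\ref{conj} to non-Haken hyperbolic manifolds. We do not prove that Haken homology spheres have irreducible $SU(2)$-representations. By the methods of \cite{KM}, that would follow from Theorem~\ref{thm:main} and the implication from left-orders to taut foliations in the L-space conjecture.

The homological hypothesis is used only to lift a circle action to the line. The circle action exists in general.

\begin{theorem}\label{thm:circle}
The fundamental group of a closed orientable hyperbolic Haken three-manifold embeds in $\Homeo(S^1)$.
\end{theorem}

The Haken hypothesis cannot be dropped, as the Weeks manifold shows \cite{CD}. The toroidal analogue is due to Boyer, Gordon and Hu \cite{BGH2}.

To prove Theorem~\ref{thm:circle} we make the Bass--Serre tree of the surface into a planar tree and let the group act on its ends. Calegari and Dunfield \cite{CD} used this device for laminations with solid torus guts. Its advantage is that nothing has to be matched across the surface. What it requires is the following statement about each side, which is the main work of the paper.

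\begin{theorem}\label{thm:boundary}
Let $M$ be a compact, connected, orientable, irreducible three-manifold with non-empty incompressible boundary, and suppose that $\pi_1(M)$ does not contain $\Z^2$. Then the set of boundary components of the universal cover of $M$ has a $\pi_1(M)$-invariant circular order.
\end{theorem}

For a fibered knot exterior, such an order comes from the circle at infinity of the fiber; compare the orders on cusps studied in \cite{FSS}. We treat boundary components of higher genus as if they were cusps too, and cut $M$ into ideal polyhedra along a sutured hierarchy of its double. Tautness of a polyhedron turns out to imply Hall's marriage condition for its faces, and this places its vertices on a circle. We then reglue the polyhedra and amalgamate the orders.

We record four consequences.

\begin{corollary}
A Haken integer homology three-sphere of Heegaard genus two has a co-orientable taut foliation.
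\end{corollary}
\begin{proof}
Li \cite{Li} proved that a closed orientable irreducible three-manifold of Heegaard genus two with left-orderable group has such a foliation. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:cover}
A hyperbolic Haken rational homology three-sphere $Y$ has a cyclic cover, of degree dividing $|H_1(Y;\Z)|$, with left-orderable fundamental group.
\end{corollary}

\begin{corollary}\label{cor:reps}
Let $Y$ be an irreducible integer homology three-sphere. If $\pi_1(Y)$ has infinitely many $SL_2(\mathbb C)$-characters, or a character taking a value that is not an algebraic integer, then $\pi_1(Y)$ is left-orderable.
\end{corollary}

\begin{corollary}\label{cor:branched}
Let $K\subset S^3$ be a prime knot whose exterior contains a closed incompressible surface that is not boundary-parallel. If a non-trivial cyclic branched cover of $K$ is an integer homology three-sphere, then its fundamental group is left-orderable.
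\end{corollary}

\subsection*{Outline}
Section~\ref{sec:orders} contains the order-theoretic tools. In Section~\ref{sec:boundary} we prove the three theorems, assuming the existence of a suitable hierarchy. That hierarchy is constructed in Section~\ref{sec:hierarchy} by adapting arguments of Gabai and Scharlemann. The last three corollaries are proved in Section~\ref{sec:cor}.

\section{Circular orders and trees}\label{sec:orders}

A \emph{circular order} on a set assigns a sign to each ordered triple of distinct elements, so that every finite subset is ordered like a subset of the oriented circle. A \emph{cut} of a non-empty circularly ordered set $S$ is a linear order on $S$ inducing the circular order. If $S$ lies in a larger circularly ordered set, then each point $x\notin S$ determines a cut of $S$, by reading around the circle from $x$. To extend the order from $S$ to a larger set is the same as to assign a cut of $S$ to each new point, and to order linearly the new points in each cut.

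Until Lemma~\ref{lem:planar}, $G$ denotes a subgroup of $\pi_1(M)$, where $M$ is compact, orientable and irreducible, $\partial M\neq\emptyset$, and $\pi_1(M)$ contains no $\Z^2$. By hyperbolization, $\pi_1(M)$ is torsion-free and word-hyperbolic, so each non-trivial element of $G$ lies in a unique maximal cyclic subgroup of $G$. Every finitely generated non-cyclic subgroup of $G$ has $b_1\ge2$, because a compact core of the corresponding cover has a boundary component of genus at least two.

The first lemma is a relative form of the Burns--Hale theorem; see \cite{ADS}.

\begin{lemma}\label{lem:convex}
If $R\le G$ is trivial or maximal cyclic, then $G/R$ has a $G$-invariant linear order.
\end{lemma}
\begin{proof}
We claim that for each finite $F\subset G\setminus R$ there are signs $\epsilon(f)$ such that no non-empty product of elements of the sets $Rf^{\epsilon(f)}R$ lies in $R$. If $F\ne\emptyset$, the bound on $b_1$ gives a non-zero homomorphism $\phi\colon\langle R,F\rangle\to\Z$ vanishing on $R$. When $\phi(f)\ne0$, choose $\epsilon(f)$ so that $\phi(f^{\epsilon(f)})>0$. Choose the remaining signs by induction on $|F|$. This proves the claim.

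By compactness, such signs can be chosen on all of $G\setminus R$. Let $P$ be the semigroup generated by the sets $Rf^{\epsilon(f)}R$. Then $RPR=P$ and $G=P\sqcup R\sqcup P^{-1}$. Declare $gR<hR$ when $g^{-1}h\in P$.
\end{proof}

\begin{lemma}\label{lem:induce}
Let a cyclic subgroup $Z\le G$ act on a countable linearly ordered set $L$, preserving the order. Suppose that $Z$ is trivial, or is maximal cyclic, or acts freely. Then the order on $L$ extends to a $G$-invariant linear order on $G\times_ZL$.
\end{lemma}
\begin{proof}
In the first two cases, order the copies of $L$ by Lemma~\ref{lem:convex}.

Otherwise $Z=\langle r^k\rangle$ with $R=\langle r\rangle$ maximal cyclic, and it suffices to order $R\times_ZL$. Embed $L$ in $\R$, preserving the order, so that the action of $r^k$ extends to a homeomorphism $g$. Let $r$ act on $\R$ by a $k$th root of $g$ with the same fixed points. This gives an $R$-equivariant map $R\times_ZL\to\R$ whose image contains no fixed point, so $R$ acts freely on the image. Order points by their images. To break ties, order one fiber in each $R$-orbit of fibers arbitrarily, and transport that order by $R$.
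\end{proof}

The next result is in the spirit of Bludov and Glass's work on amalgams of ordered groups \cite{BG}. We write $G_v$ and $G_e$ for stabilizers, and count the trivial group as cyclic.

\begin{proposition}\label{prop:amalgam}
Let $G$ act without inversions on a tree $T$, and let $X$ be a countable $G$-set. Suppose that a non-empty subtree $T_x$ is assigned equivariantly to each $x\in X$. Put $X_v=\{x: v\in T_x\}$ for a vertex $v$, and $X_e=X_v\cap X_w$ for an edge $e=vw$. Suppose that the sets $X_v$ carry a $G$-invariant family of circular orders which agree on the sets $X_e$, and that:
\begin{enumerate}[label=(\alph*)]
\item each $X_e$ is non-empty, and each cut of $X_e$ has cyclic stabilizer in $G_e$;
\item if $r\in G_v$ fixes a cut of $X_v$, and a non-trivial power of $r$ fixes a point $x\notin X_v$, then $r$ fixes the edge at $v$ that points towards $T_x$.
\end{enumerate}
Then these orders extend to a $G$-invariant circular order on $X$.
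\end{proposition}
\begin{proof}
Put $X_v^n=\{x:d(v,T_x)\le n\}$ and $X_e^n=X_v^n\cap X_w^n$. Since $T_x$ is a subtree,
\[
X_e^{n+1}=X_v^n\cup X_w^n,\qquad
X_v^{n+1}\setminus X_v^n=\bigsqcup_{e\ni v}\bigl(X_e^{n+1}\setminus X_v^n\bigr).
\]
Suppose inductively that the sets $X_v^n$ have been ordered invariantly, with the orders agreeing on the sets $X_e^n$.

Orient the edges of $T$ invariantly, and let $e$ run from $v$ to $w$. Each point of $X_e^{n+1}\setminus X_e^n$ lies in exactly one of $X_v^n$ and $X_w^n$, and so determines a cut of $X_e^n$. In each cut, put the points of $X_v^n$ before those of $X_w^n$. This orders $X_e^{n+1}$, extending both given orders, and the resulting family is invariant.

Each point of $X_v^{n+1}\setminus X_v^n$ now determines a cut of $X_v^n$. Fix such a cut $\xi$, with stabilizer $K\le G_v$. The new points in $\xi$ form a disjoint union $\bigsqcup_eL_e$ of linearly ordered sets, where $L_e\subset X_e^{n+1}$. By (a), the group $K_e=K\cap G_e$ is cyclic. If it is neither trivial nor maximal cyclic in $K$, then it is generated by a power of some $r\in K\setminus G_e$, and (b) shows that it acts freely on $L_e$. So Lemma~\ref{lem:induce} orders each set $K\cdot L_e=K\times_{K_e}L_e$. Placing these sets one after another gives a $K$-invariant order on $\bigsqcup_eL_e$.

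Do this for one pair $(v,\xi)$ in each $G$-orbit, and transport. We obtain an invariant family of orders on the sets $X_v^{n+1}$ extending those on the sets $X_e^{n+1}$, which completes the induction. Taking the union over $n$, each vertex gives an order on $X$. Adjacent vertices give the same order, so this order is $G$-invariant.
\end{proof}

Finally, here is the planar tree argument; compare \cite{CD}.

\begin{lemma}\label{lem:planar}
Let a countable group $\Gamma$ act on a tree whose vertices have valence at least two, with left-orderable edge stabilizers. Suppose that the sets of edges at the vertices carry an invariant family of circular orders. Then $\Gamma$ embeds in $\Homeo(S^1)$.
\end{lemma}
\begin{proof}
Three distinct ends span a tripod, and we order them as the three edges at its center. This is a circular order on the ends, since every finite subtree has a planar embedding realizing the orders at its vertices.

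The stabilizer $H$ of an end has a homomorphism to $\Z$ whose kernel is an increasing union of subgroups of edge stabilizers. Hence $H$ is left-orderable. Replace each point of the circularly ordered set $\Gamma/H$ by the corresponding linearly ordered coset. This gives a left-invariant circular order on $\Gamma$, and a countable group with such an order embeds in $\Homeo(S^1)$ \cite{Calegari}.
\end{proof}

\section{Ordering the boundary}\label{sec:boundary}

\subsection{Mirrored sutured manifolds}
We follow \cite{Gabai}. All sutures are annuli. The surfaces $R_+$ and $R_-$ are oriented so that both induce the given orientation on the cores of the sutures. A sutured manifold $(W,\gamma)$ is \emph{taut} if $W$ is irreducible and $R_\pm$ are incompressible, have no sphere components, and minimize $\chi_-$ in $H_2(W,\gamma)$.

\begin{definition}
A \emph{mirrored sutured manifold} is a compact connected oriented three-manifold $N$, with a decomposition of its non-empty boundary into subsurfaces
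\[
\partial N=Q\cup\gamma\cup R_+\cup R_-,
\]
such that doubling along $Q$ gives a sutured manifold $\widehat N$ with sutures $\widehat\gamma$ and surfaces $\widehat R_\pm$. The components of $R_\pm$ are called \emph{faces}, and are required to have non-empty boundary. We call $N$ \emph{taut} if $\widehat N$ is taut.
\end{definition}

The components of $\gamma$ are annuli, and rectangles with two opposite sides on $Q$. If $Q=\emptyset$, then $\widehat N$ consists of two copies of $N$.

A \emph{mark} is a thin rectangle in $\gamma$ running across from $R_-$ to $R_+$. Given finitely many disjoint marks, the \emph{cusp region} is the union of $Q$ and the marks. The \emph{cusps} are the components of its preimage in the universal cover $\widetilde N$, and $X(N)$ is the set of cusps.

An \emph{ideal surface} is a compact connected oriented surface $F$ with finitely many disjoint distinguished arcs and circles in $\partial F$. The components of their preimage in $\widetilde F$ are the \emph{vertices} of $\widetilde F$. They lie along the boundary of a disc, so they have a \emph{natural} circular order. A \emph{monogon} is a disc with one distinguished arc. Each face of $N$ is an ideal surface, in which the intersection with the cusp region is distinguished.

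\begin{lemma}\label{lem:surface}
Let $F$ be an ideal surface in which each boundary circle meets the distinguished set.
\begin{enumerate}
\item Every cut of the vertex set of $\widetilde F$ has cyclic stabilizer in $\pi_1(F)$.
\item Cut $F$ along disjoint proper arcs with ends in the distinguished set, and suppose that no piece is a monogon. Then the vertices of each lifted piece inject into those of $\widetilde F$, preserving the order. An injection from the vertices of $\widetilde F$ to a circularly ordered set preserves the order if it does so on every lifted piece.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $\pi_1(F)$ is not cyclic. The complement of the distinguished set then has a hyperbolic metric of finite area with geodesic boundary, and the vertices become distinct points of $\partial\mathbb H^2$. The stabilizer of a cut fixes the point of $\partial\mathbb H^2$ at which the linear order begins. It is therefore cyclic.

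(2) If two vertices of a piece lay on one vertex of $\widetilde F$, then some lifted arc would have both ends on that vertex, and an outermost such arc would cut off a monogon. For the last statement, add the lifted pieces one at a time. A new piece is attached along an arc with ends $p\ne q$. The old vertices map into one of the two intervals bounded by the images of $p$ and $q$, and the new vertices map into the other.
\end{proof}

\begin{lemma}\label{lem:inject}
If $N$ is taut, then $N$ is irreducible, $Q$ and the faces are $\pi_1$-injective, and distinct vertices of a lifted face lie on distinct cusps.
\end{lemma}
\begin{proof}
A compressing disc for $Q$ would double to an essential sphere. So $Q$ is incompressible, and $N$ is irreducible. A face $V$ is a retract of its double $\widehat V$, which is $\pi_1$-injective in $\widehat N$. Hence $V$ is $\pi_1$-injective in $N$.

A lifted mark meets a lifted face at most once. Suppose that a path in $\widetilde V$ joins two distinct vertices on the same lift of $Q$. Its projection doubles to a loop that is essential in $\widehat V$ and null-homotopic in $\widehat N$, which is impossible.
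\end{proof}

\begin{definition}
A taut $N$ is \emph{orderable} if, for every choice of marks, $X(N)$ has a $\pi_1(N)$-invariant circular order that induces the natural order on the vertices of each lifted face. It is \emph{root-closed} if an element of $\pi_1(N)$ fixes a cusp whenever a non-trivial power of it does.
\end{definition}

Lifted marks have trivial stabilizers, so the second condition does not depend on the marks.

\begin{theorem}\label{thm:orderable}
If $N$ is taut and root-closed, and $\pi_1(N)$ contains no $\Z^2$, then $N$ is orderable.
\end{theorem}

The proof is by induction, cutting along two kinds of oriented, properly embedded surface $D\subset N$. A \emph{product disc} meets each of $R_+$ and $R_-$ in one arc. Each of its other two boundary arcs lies in $\gamma$ or in $Q$, and at least one lies in $\gamma$. A \emph{groomed surface} (compare \cite{Gabai2}) is a connected surface with $[\partial D]\neq0$ in $H_1(\partial N)$ whose boundary satisfies the following.
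\begin{enumerate}[label=(G\arabic*)]
\item In each face, it consists either of parallel, coherently oriented, non-separating closed curves, or of arcs that meet each boundary circle of the face always with the same sign.
\item In each component of $\gamma$, it consists of parallel, coherently oriented curves or arcs. These either run along the core in its direction or, in an annulus, cross from one side to the other.
\end{enumerate}
Empty intersections are allowed. In both cases, decomposing $\widehat N$ along $\widehat D$ gives the double of a manifold $N'$, obtained by cutting $N$ along $D$, whose components are mirrored sutured manifolds. The following is proved in Section~\ref{sec:hierarchy}.

\begin{proposition}\label{prop:hierarchy}
Taut mirrored sutured manifolds have a complexity, valued in a well-ordered set, with the following property. If $N$ is not a ball, then it contains a product disc or a groomed surface for which every component of $N'$ is taut and has smaller complexity than $N$.
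\end{proposition}

\subsection{Polyhedra and regluing}

\begin{lemma}\label{lem:ball}
If $N$ is taut and is a ball, then it is orderable.
\end{lemma}
\begin{proof}
We may assume that $Q\ne\partial N$. By Lemma~\ref{lem:inject}, the faces and the components of $Q$ are discs. If a suture of $\widehat N$ bounds a disc, then its component of $\widehat N$ is a ball with one suture. In that case $N$ has two faces, all cusps lie along their common boundary, and we order the cusps accordingly.

Otherwise the components of $Q$ and $\gamma$ are the vertices and edges of a connected graph in $\partial N$ with no loops. The sutures orient the edges, and each face is bounded by a directed cycle. Each edge separates a positive face from a negative face. A face with $k$ edges doubles to a sphere with $k\geq2$ holes, which has $\chi_-=k-2$. Since $\chi(\widehat R_+)=\chi(\widehat R_-)$, there are equally many positive and negative faces.

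Let $I$ be a non-empty proper set of negative faces, and let $J$ be the set of positive faces sharing an edge with a member of $I$. We claim that
\begin{equation}\label{eq:hall}
|J|\ge|I|+1.
\end{equation}
Let $a$ be the number of edges on faces in $I$, and let $b$ be the number of other edges on faces in $J$. The latter edges form the frontier of the union of the faces in $I\cup J$, so $b>0$. Join them across the vertex discs, by arcs cutting off the sectors outside this union. We obtain $m\ge1$ disjoint directed circles, each containing at least two edges.

Remove the faces in $J$ from $R_+$. Replace them by the faces in $I$ and by $m$ disjoint discs spanning these circles, and push the result into $N$. The new surface runs once along each edge, in the positive direction. Since $N$ is a ball, it is homologous to $R_+$ in $H_2(N,Q\cup\gamma)$. Its double is thus homologous to $\widehat R_+$, and tautness gives
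\[
(a-2|I|)+(b-2m)\ \ge\ a+b-2|J|.
\]
This proves \eqref{eq:hall}.

By \eqref{eq:hall}, Hall's condition still holds after we delete the two faces adjacent to any given edge. So every edge belongs to a set of edges that meets each face exactly once. Averaging over all such sets gives weights $\theta(e)>0$ on the edges which sum to $1$ around each face. Subdivide the edges at the marks, and divide each weight into positive parts.

Modulo $\Z$, the cochain $\theta$ is a cocycle on the sphere $\partial N$. It is therefore the coboundary of a map $X(N)\to\R/\Z$. The vertices of each face map to distinct points in their natural order. Pull back the circular order of $\R/\Z$, breaking ties arbitrarily.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $N$ be as in Theorem~\ref{thm:orderable}. Let $D$ be a product disc or a groomed surface for which the components of $N'$ are taut. Then these components are root-closed. If they are orderable, so is $N$.
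\end{lemma}
\begin{proof}
\emph{Step 1: making $D$ ideal.} Fix marks on $N$. We are free to slide them along $\gamma$ and to add more, since an order on the larger set of cusps restricts to the smaller. So assume that each component of $\gamma$ has at least two marks, that each arc of $\partial D$ crossing $\gamma$ is the center line of a mark, and that curves running along $\gamma$ cross each mark on their way once.

Suppose that $\partial D$ meets a face $V$ in closed curves. In $N'$, the face continues smoothly into a copy of $D$ on one side of each curve, and there is a new suture on the other side. The curves are parallel, coherent and non-separating. We can therefore isotope $D$, pushing nested fingers of these curves towards the smooth side, until the fingers just enter the cusp region. (A similar move appears in \cite{Lackenby}.) The tip of each finger cuts off a small disc from the cusp region. In $N'$ this disc lies across the new suture, and we regard it as a mark. The pieces of the old marks are also marks in $N'$.

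With these marks, the cusp region of $N'$ is that of $N$ cut along $D$. Moreover $D$ is an ideal surface in which every boundary circle meets the cusp region. By (G1), the definition of a product disc and Lemma~\ref{lem:inject}, each lifted arc of $\partial D$ outside the cusp region joins two distinct cusps. So neither $D$ nor any piece into which it cuts a face of $N$ is a monogon.

The faces of $N'$ are assembled from these pieces and two copies of $D$, glued along arcs and with their given orientations. By Lemmas~\ref{lem:surface}(2) and~\ref{lem:inject}, the surface $D$ is $\pi_1$-injective, and the vertices of $\widetilde D$ lie on distinct cusps of $N'$ on each side.

\emph{Step 2: the tree.} Let $T$ be the tree dual to the preimage of $D$ in $\widetilde N$. Its vertices correspond to copies of the universal covers of the components of $N'$. For $x\in X=X(N)$, let $T_x$ be the subtree of pieces that meet $x$.

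The cusp $x$ is simply connected, so the lifts of $\partial D$ in $x$ have a dual tree, which maps onto $T_x$. This map is locally injective by the last sentence of Step 1, and so it is injective. Thus $x$ meets each piece and each lift of $D$ in a connected set. In the notation of Proposition~\ref{prop:amalgam}, this says that $X_v$ is the set of cusps of the piece $v$, and that $X_e$ is the set of vertices of a lift of $D$. In particular, the components of $N'$ are root-closed.

\emph{Step 3: the order.} Suppose that the components of $N'$ are orderable. This gives an invariant family of orders on the sets $X_v$. Both sides induce the natural order on $X_e$. Condition (a) is Lemma~\ref{lem:surface}(1). For (b), if a non-trivial power of $r\in G_v$ fixes $x$, then $r$ fixes $x$, and so fixes the path from $v$ to $T_x$. Proposition~\ref{prop:amalgam} now gives an invariant circular order on $X$.

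A lifted face of $N$ is cut into pieces, each of which lies in a lifted face of $N'$. The order is natural on the vertices of each piece. By Lemmas~\ref{lem:inject} and~\ref{lem:surface}(2), it is natural on the vertices of the whole face.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orderable}]
Use induction on the complexity of Proposition~\ref{prop:hierarchy}. Lemma~\ref{lem:ball} handles balls, and Lemma~\ref{lem:glue} is the inductive step. The groups of the components of $N'$ are subgroups of $\pi_1(N)$, so they contain no $\Z^2$.
\end{proof}

\subsection{Main Result}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By the characteristic submanifold theorem and hyperbolization of pared manifolds (see \cite{Morgan}), there are finitely many disjoint essential annuli that cut $M$ into pieces of three types:
\begin{enumerate}[label=(\roman*)]
\item solid tori;
\item $I$-bundles over surfaces of negative Euler characteristic, whose vertical boundary consists of the annuli;
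\item hyperbolic pieces in which the annuli are rank one cusps and the rest of the boundary is totally geodesic.
\end{enumerate}
Let $T$ be the dual tree, let $X$ be the set of components of $\partial\widetilde M$, and let $T_x$ be the subtree of pieces meeting $x$. The two boundary lines of a lifted annulus lie on different members of $X$. As in Step 2 above, it follows that $X_v$ is the set of components in which the piece $v$ meets $\partial\widetilde M$, and that each $X_e$ has two elements.

In type (i), the set $X_v$ is finite and is arranged cyclically around the core, with $G_v$ acting by rotations. In type (ii) it has two elements. For a piece $N$ of type (iii), put $Q=N\cap\partial M$, let $R_+$ be the union of the annuli, and put $\gamma=R_-=\emptyset$. Then $\widehat N$ is hyperbolic of finite volume, so $N$ is taut.

Such an $N$ is also root-closed. Suppose that a non-trivial power of $r$ preserves a boundary plane. If $r$ is loxodromic, then its axis lies in that plane and in no other, so $r$ preserves the plane. If $r$ is parabolic, then it lies in the group of an annulus adjacent to that plane, and again preserves it. So Theorem~\ref{thm:orderable} gives an invariant order on $X_v$.

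We apply Proposition~\ref{prop:amalgam}. The orders agree on the two-element sets $X_e$, and (a) holds because $G_e$ is cyclic. In (b), a non-trivial power of $r$ fixes the edge $e$ in question, and we must show that $r\in G_e$.
\begin{itemize}
\item In type (i), a rotation that fixes a cut is trivial, so $r$ fixes every edge at $v$.
\item In type (ii), $r$ fixes a cut and hence both points of $X_v$. It therefore lies in the group of a horizontal boundary component. This surface is orientable, so the boundary subgroup $G_e$ is maximal cyclic in its group.
\item In type (iii), $G_e$ is a maximal parabolic subgroup, and so contains $r$.
\end{itemize}
Thus $X$ has an invariant circular order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Call the manifold $Y$, and let $\Sigma\subset Y$ be a connected two-sided incompressible surface of positive genus. Each component $M$ of $Y$ cut along $\Sigma$ satisfies the hypotheses of Theorem~\ref{thm:boundary}. In the Bass--Serre tree of $\Sigma$, the edges at a vertex are the boundary components of a copy of some $\widetilde M$. There are at least two of them, and Theorem~\ref{thm:boundary} orders them invariantly. The edge stabilizers are orientable surface groups, which are left-orderable. Now apply Lemma~\ref{lem:planar}.
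\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By hyperbolization, $Y$ either contains an embedded incompressible torus or is hyperbolic. In the first case $\pi_1(Y)$ is left-orderable by \cite{BGH}. In the second, Theorem~\ref{thm:circle} gives a faithful action on $S^1$. Its Euler class lies in $H^2(\pi_1(Y);\Z)=H^2(Y;\Z)=0$. So the action lifts to a faithful orientation-preserving action on $\R$.
\end{proof}

\section{Review of sutured hierarchies, with a reflection}\label{sec:hierarchy}

This section proves Proposition~\ref{prop:hierarchy}. The arguments are those of Gabai \cite{Gabai} and Scharlemann \cite{Sch}. We need only check that the decomposing surfaces can be chosen symmetric under the reflection of $\widehat N$.

\subsection{Taut decompositions}
A product disc in a sutured manifold is \emph{trivial} if it cuts off a ball with one suture. A decomposing surface $S$ is \emph{conditioned} if the components of $\partial S$ in each suture are coherently oriented, and no non-empty collection of closed curves of $\partial S\cap R_\pm$ is zero in $H_1(R_\pm,\partial R_\pm)$. We use the following facts.

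\begin{theorem}\label{thm:review}
Let $(W,\gamma)$ be a connected sutured manifold.
\begin{enumerate}
\item If $W$ decomposes to a taut sutured manifold, then $W$ is taut or is a solid torus without sutures. Decomposition along a product disc preserves tautness.
\item If $W$ is taut and $k\geq0$, then every singular surface representing $k[R_+]\in H_2(W,\gamma)$ has $\chi_-\ge k\chi_-(R_+)$.
\item Connected taut sutured manifolds have a complexity $c$, valued in a well-ordered set, with the following property. Let $W\leadsto W'$ be a taut decomposition along a product disc or a connected conditioned surface $S$. Then each component $W_0'$ of $W'$ has $c(W_0')\le c(W)$. The inequality is strict if $S$ is non-separating and every product disc in $W$ is trivial.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Lemmas 3.5 and 3.12]{Gabai}. Part (2) is the equality of the singular and embedded norms, applied to the double of $W$ along $R_+\cup R_-$; see \cite[Lemma 3.7 and Corollary 6.18]{Gabai}. Part (3) is \cite[Definition 4.12, Remark 4.13 and Theorem 4.17]{Sch}; see also \cite[Section 4]{Gabai} and \cite[Section 3]{FK}.

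\subsection{Symmetric surfaces}
In the next two lemmas, $N$ is taut and is not a ball.

\begin{lemma}\label{lem:disc}
If $\widehat N$ has a non-trivial product disc, then $N$ has a product disc $D$ such that a component of $\widehat D$ is non-trivial.
\end{lemma}
\begin{proof}
Choose a non-trivial product disc $\Delta$ that is transverse to $Q$, crosses the sutures away from $Q$, and minimizes $|\Delta\cap Q|$. Since $Q$ is incompressible and $\widehat N$ is irreducible, $\Delta\cap Q$ contains no circles.

Suppose that some arc of $\Delta\cap Q$ has both ends on $\widehat R_+$, or both on $\widehat R_-$. An outermost such arc cuts off a half-disc whose other side lies in a face. By Lemma~\ref{lem:inject}, that side is parallel into $Q$ within the face. Incompressibility and irreducibility then give an isotopy removing the arc, contrary to minimality.

So every arc joins $\widehat R_+$ to $\widehat R_-$. After reflecting if necessary, an outermost piece $D$ of $\Delta$ is a product disc in $N$. If $D=\Delta$, we are done. Otherwise $\widehat D$ is a single product disc. If it were trivial, it would cut off a ball with one suture, invariant under the reflection. Half of this ball is a product region between $D$ and a rectangle in $Q$, and pushing across it would reduce $|\Delta\cap Q|$.
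\end{proof}

\begin{lemma}\label{lem:groomed}
There is a groomed surface $D\subset N$ such that the decomposition of $\widehat N$ along $\widehat D$ is taut. Each component of $\widehat D$ is conditioned and non-separating.
\end{lemma}
\begin{proof}
We follow \cite[Theorem 3.13]{Gabai} and \cite[Section 2]{Sch}.

\emph{The boundary.} Since $\partial N$ has positive genus, some $z\in H^1(N;\Z)$ is non-zero on $\partial N$. Choose a dual multicurve on $\partial N$, and push its crossings with the rectangles of $\gamma$ into $Q$. For a face $V$, every class in $H_1(V,\partial V)$ has a representative as in (G1). We can substitute these representatives at the cost of changing the multicurve in $Q\cup\gamma$. After adding copies of the null-homologous multicurve $\partial R_+$ and cancelling opposite curves, (G2) holds too.

The multicurve bounds a surface dual to $z$. Let $S_0\subset\widehat N$ be its double. Then $S_0$ is conditioned, since no non-empty collection of the curves or arcs in (G1) is zero in $H_1(V,\partial V)$.

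\emph{Minimizing.} Let $S_k$ be the oriented sum of $S_0$ with $k$ pushed-in copies of $\widehat R_+$. Its boundary still satisfies (G1) and (G2). Let $\mathcal S_k$ be the set of oriented embedded surfaces $S$ without sphere components such that $\partial S=\partial S_k$ and the cycle $S-S_k$ is null-homologous. Put
\[
m_k=\min\{-\chi(S):S\in\mathcal S_k\}.
\]
No suture bounds a disc, as $N$ is not a ball. So the number of disc components of $S\in\mathcal S_k$ is bounded independently of $k$.

The sum of $S\in\mathcal S_k$ with $\widehat R_+$ lies in $\mathcal S_{k+1}$; no spheres appear because $S$ is conditioned. Hence $m_k+k\chi(\widehat R_+)$ is non-increasing. It is also bounded below. Indeed, gluing $S$ to $-S_0$ along their common boundary in $\widehat R_\pm$ gives a singular surface representing $k[\widehat R_+]$, with $\chi_-$ at most $-\chi(S)$ plus a constant, and Theorem~\ref{thm:review}(2) applies. We can therefore fix $k$ with
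\begin{equation}\label{eq:stable}
m_{k+1}=m_k-\chi(\widehat R_+).
\end{equation}

\emph{Symmetrizing.} Take a minimizer in $\mathcal S_k$. Isotope it, fixing its boundary, so that it is transverse to $Q$ and no circle of intersection bounds a disc in it. Its two halves then double to surfaces without sphere components. Both doubles lie in $\mathcal S_k$, because $S_k$ is symmetric. Their Euler characteristics average to $-m_k$, so both are minimizers. Let $S$ be one of them, with any compressible tori discarded. By minimality $S$ is incompressible, so decomposing along $S$ gives an irreducible sutured manifold $(W',\gamma')$.

\emph{Tautness.} After pushing, each of $R_\pm(\gamma')$ is a member of $\mathcal S_{k+1}$, and by \eqref{eq:stable} it is a minimizer. Its components other than tori are therefore incompressible. Its tori are copies of components of $S$ or of $\widehat R_\pm$, and are incompressible too. So a component of $W'$ in which a suture bounds a disc is a ball with one suture.

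In any other component, a surface homologous to $R_\pm(\gamma')$ can be capped and tubed along $\gamma'$, without increasing $\chi_-$, until its boundary consists of the cores of the sutures. After spheres are discarded it has $\chi_-=-\chi$. Minimality in $\mathcal S_{k+1}$ now shows that $R_\pm(\gamma')$ minimize $\chi_-$. Thus $W'$ is taut.

The surface $S\cap N$ is dual to $z$, so it has a component $D$ with $[\partial D]\ne0$. Then $D$ is groomed, and the components of $\widehat D$ are conditioned and non-separating. Decompose first along $\widehat D$ and then along the rest of $S$. By Theorem~\ref{thm:review}(1) the intermediate manifolds are taut. The exceptional solid torus does not occur, since the closed components of their surfaces $R_\pm$ are incompressible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hierarchy}]
Let $W$ be a component of $\widehat N$. Define the complexity of $N$ to be the pair consisting of $c(W)$ and the total genus of $\partial W$, ordered lexicographically.

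If $W$ has a non-trivial product disc, take $D$ from Lemma~\ref{lem:disc}. The decomposition is taut and does not increase $c$, and every resulting component has smaller boundary genus.

Otherwise take $D$ from Lemma~\ref{lem:groomed}. Then $\widehat D\cap W$ has one or two components. By Theorem~\ref{thm:review}(3), decomposing along the first strictly decreases $c$, and decomposing along the second does not increase it.
\end{proof}

\section{Covers and characters}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Let $\Gamma=\pi_1(Y)$, and let $e\in H^2(\Gamma;\Z)$ be the Euler class of the action in Theorem~\ref{thm:circle}. Since $H^2(\Gamma;\mathbb Q)=0$, the class $e$ is the Bockstein of a homomorphism $\phi\colon\Gamma\to\mathbb Q/\Z$. The image of $\phi$ is cyclic, of order dividing $|H_1(Y;\Z)|$. The class $e$ vanishes on $\ker\phi$, so this subgroup acts faithfully on $\R$.
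\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reps}]
Under either hypothesis, $\pi_1(Y)$ acts on a simplicial tree without a global fixed point \cite{CS,Bass}. Such an action gives an incompressible surface \cite{CS}. So $Y$ is Haken, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:branched}]
Cyclic branched covers of prime knots in $S^3$ are irreducible \cite{Plotnick}. Gordon and Litherland \cite{GL} show that they contain incompressible surfaces of positive genus when the knot exterior contains a closed incompressible surface that is not boundary-parallel. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
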